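\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}\newcommand{\IT}{\mathbb T}
\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ran}{r_{\rm an}}\newcommand{\rsub}{r_{\rm sub}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ree}{Re}\DeclareMathOperator{\imm}{Im}

\begin{document}

\title[The Inverse Spectral Problem Beyond Small Coupling]{The Inverse Spectral Problem for the Quasi-Periodic Schr\"odinger Equation Beyond Small Coupling}
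\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the equation
$$
-\psi''(x)+V(\theta+x\omega)\psi(x)=E\psi(x),\qquad x\in\IR,
$$
with $V$ real analytic and of mean zero on $\IT^\nu$, and $\omega$ Diophantine. We assume no smallness. Call $V$ subcritical if the Lyapunov exponent vanishes on the spectrum for all phases in some complex strip. We prove that the subcritical potentials are in one-to-one correspondence with the exponentially decaying sequences $(z_m)$ of complex numbers. The moduli $|z_m|$ are the Marchenko--Ostrovskii heights of the gaps, the arguments are coordinates on the isospectral torus, and $V$ is given by an explicit series. The sharp relation between the rate of decay and the width of the strip is found. This characterizes the spectra of all subcritical potentials, for any number of frequencies, and describes their isospectral sets, Floquet solutions and KdV evolution.
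\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of the Main Results}\label{sec.1}

For periodic potentials the inverse spectral problem was settled fifty years ago by Marchenko and Ostrovskii \cite{MO} and by McKean and Trubowitz \cite{MT1}. Damanik and Goldstein \cite{DG1} put forward the corresponding program for quasi-periodic potentials such as $c_1\cos(2\pi x)+c_2\cos(2\pi\alpha x)$. It consists of four questions.

\smallskip
\textsc{Problem 1}\quad\textit{What are the generalized eigenfunctions and the gaps?}

\textsc{Problem 2}\quad\textit{Which potentials have the same spectrum as a given one?}

\textsc{Problem 3}\quad\textit{Which sets occur as spectra when the frequencies are prescribed?}

\textsc{Problem 4}\quad\textit{How does the potential evolve under the KdV equation?}
\smallskip

We make two comments.

$(1)$ For small analytic potentials the answers are known, and they resemble the periodic ones. It is stressed in \cite{DG1} that one wants a method which is not tied to the size of the potential.

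$(2)$ Answers of this kind cannot hold at all couplings, since large potentials may have exponentially decaying eigenfunctions \cite{FSW}. Avila's global theory \cite{Av} suggests that their natural range is the subcritical regime. In this work we solve the four problems in all of that regime.

\medskip

We turn to the statements. Let $\IT^\nu=\IR^\nu/\IZ^\nu$, $e(t)=\exp(2\pi it)$, $|m|=\sum|m_j|$ and $m\omega=\sum m_j\omega_j$. Throughout, $\omega\in\IR^\nu$ is fixed and obeys
\begin{equation}\label{eq:dioph}
|m\omega|\ge a_0|m|^{-b_0},\qquad m\in\IZ^\nu\setminus\{0\},
\end{equation}
with some $a_0>0$, $b_0\ge1$. By a \emph{potential} we mean a real analytic function $V:\IT^\nu\to\IR$ of mean zero. The spectrum $\Sigma$ of
\begin{equation}\label{eq:schr}
-\psi''(x)+V(\theta+x\omega)\psi(x)=E\psi(x)
\end{equation}
does not depend on $\theta\in\IT^\nu$. Set $\IT_r=\{\theta\in\IC^\nu/\IZ^\nu:\max_j|\imm\theta_j|<r\}$, and let $\ran(V)$ be the supremum of all $r$ such that $V$ is holomorphic in $\IT_r$. Let $T(x;E,\theta)$ be the transfer matrix of \eqref{eq:schr} from $0$ to $x$, and
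$$
L(E,y)=\lim_{x\to\infty}\frac1x\int_{\IT^\nu}\log\|T(x;E,\theta+iy)\|\,d\theta,\qquad L(E)=L(E,0).
$$
We call $V$ \emph{subcritical} if for some $0<r\le\ran(V)$,
$$
L(E,y)=0\quad\text{for all $E\in\Sigma$ and all $y\in\IR^\nu$ with $\max_j|y_j|<r$}.
$$
The supremum of these $r$ is denoted by $\rsub(V)$.

Let $N$ be the integrated density of states, and set
$$
\cM=\{m\in\IZ^\nu:m\omega>0\},\qquad k_m=\pi m\omega .
$$
On each bounded gap, $N=m\omega$ for a unique $m\in\cM$; see \cite{JM}. We write $G_m=(E_m^-,E_m^+)$ for this gap, $\gamma_m$ for its length, and $h_m=\sup_{G_m}L$ for its \emph{height}. If the label $m$ does not occur, then $\gamma_m=h_m=0$.

Let $\cZ$ be the space of all complex sequences $z=(z_m)_{m\in\cM}$ with
$$
r(z):=\liminf_{|m|\to\infty}\frac{-\log|z_m|}{2\pi|m|}>0 .
$$
Write $z_m=h_me(\vp_m)$ with $h_m\ge0$. The sequence $h$ defines the slits $\Gamma_m=[k_m-ih_m,k_m+ih_m]$ and the \emph{comb}
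$$
\cD(h)=\{k:\Ree k>0,\ \imm k>0\}\setminus\bigcup_m\Gamma_m .
$$
Suppose that $\kappa$ maps the upper half-plane $\IC_+$ conformally onto $\cD(h)$, is continuous up to $\IR$, and obeys
\begin{equation}\label{eq:norm}
\kappa(E)=\sqrt E+o(|E|^{-1/2}),\qquad E\to-\infty .
\end{equation}
Then we put $\Sigma(h)=\kappa^{-1}([0,\infty))$. Two such maps differ by an affine change of $E$, which is trivial by \eqref{eq:norm}. The existence of $\kappa$ is part of Theorem~A.

Next, regard the slits as conductors in the right half-plane. The Green energy of a real signed measure $\lambda$ is
$$
I(\lambda)=\iint\log\Big|\frac{k+\overline{k'}}{k-k'}\Big|\,d\lambda(k)\,d\lambda(k').
$$
Let $\cM_h=\{m:h_m>0\}$. For a finitely supported integer sequence $n=(n_m)_{m\in\cM_h}$, let $\cE(n)$ be the infimum of $I(\lambda)$ over all $\lambda$ which are carried by finitely many slits and obey $I(|\lambda|)<\infty$ and $\lambda(\Gamma_m)=n_m$ for every $m\in\cM_h$. With $\partial_\omega=\sum\omega_j\partial_{\theta_j}$, set
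\begin{equation}\label{eq:tau}\tau_z(\theta)=\sum_n\exp(-\cE(n))\,e\Big(\sum_mn_m(\vp_m+m\theta)\Big),\qquad V_z=-2\,\partial_\omega^2\log\tau_z .
\end{equation}
If $z$ has finite support, this is the Its--Matveev formula (see Lemma~\ref{lem:period}), and we call $V_z$ a \emph{finite-gap potential}.

\begin{thma}
Let $z\in\cZ$ be arbitrary and $h_m=|z_m|$. Then $\tau_z$ is holomorphic in $\IT_{r(z)}$ and positive on $\IT^\nu$. The function $V_z$ is a subcritical potential, its heights are the numbers $h_m$, and its spectrum is $\Sigma(h)$.
\end{thma}

Our main result says that there are no other subcritical potentials.

\begin{thmb}
For a potential $V$ the following conditions are equivalent.

$(1)$ $V$ is subcritical.

$(2)$ $L$ vanishes on $\Sigma$, and the heights decay exponentially in $|m|$.

$(3)$ $\Sigma=\Sigma(h)$ for some non-negative $h\in\cZ$.

$(4)$ $V=V_z$ for some $z\in\cZ$.

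$(5)$ For some $r>0$, $V$ is a uniform limit on $\IT_r$ of finite-gap potentials.

\noindent The map $z\mapsto V_z$ is a bijection from $\cZ$ onto the set of subcritical potentials, and
\begin{equation}\label{eq:radius}
\rsub(V_z)=\min\big(\ran(V_z),\,r(z)\big).
\end{equation}
\end{thmb}

The three parts of the next theorem address Problems 1, 2 and 4.

\begin{thmc}
Let $V=V_z$ be a subcritical potential.

$(1)$ There are $A,C$ with $C^{-1}|m|^{-A}|z_m|\le\gamma_m\le C|m||z_m|$ for all $m$. The spectrum is homogeneous, and it is purely absolutely continuous for every $\theta$. For all $E\in\Sigma$ outside a set of Hausdorff dimension zero, \eqref{eq:schr} has a basis of solutions $\psi,\overline\psi$ with $\psi(x)=e^{i\pi N(E)x}u_E(\theta+x\omega)$ and $u_E$ holomorphic in $\IT_{\rsub(V)}$.

$(2)$ A real almost periodic function $W$ of mean zero has the same spectrum as $V$ if and only if $W(x)=V_{z'}(x\omega)$ with $|z'_m|=|z_m|$ for all $m$.

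$(3)$ There are real numbers $\zeta_m$ such that, with $z_m(t)=e(\zeta_mt)z_m$, the function $u(t,x)=V_{z(t)}(\theta+x\omega)$ solves $\partial_tu-6u\partial_xu+\partial_x^3u=0$ for all $t\in\IR$. In particular, $u$ is almost periodic in time and analytic in a strip that does not depend on time.
\end{thmc}

\begin{remark}
$(1)$ For a subcritical trigonometric polynomial, \eqref{eq:radius} and Theorem~C identify the exponential rate of decay of the gaps as $2\pi\rsub(V)$. In general $\ran$ cannot be dropped from \eqref{eq:radius}, because non-zero finite-gap potentials have poles.

$(2)$ Let $\nu=2$. Then $L(E,y)$ is given by a one-frequency cocycle on a Poincar\'e section. By \cite{Av}, it is continuous, its slopes are quantized, and a cocycle with zero slope and positive exponent is uniformly hyperbolic. Also $L(E,y)=O(E^{-1/2})$ as $E\to+\infty$. Hence $V$ is subcritical as soon as each $E\in\Sigma$ is subcritical in the sense of \cite{Av}, and this is an open condition. For the two-cosine potential it holds on an open set of couplings $(c_1,c_2)$ which contains both axes.

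$(3)$ By Theorem~A, every subset of $\cM$ is the set of labels of the open gaps of some potential. Compare this with the discrete one-frequency operator at positive Lyapunov exponent, where the gaps are always dense \cite{GJY}.

$(4)$ The solution in Theorem~C is the only bounded one with its initial data \cite{CKV}.

$(5)$ We do not solve Problems 1--4 for potentials that are not subcritical. Theorem~B shows that for these the spectrum is never of the form $\Sigma(h)$ with $h\in\cZ$, and that finite-gap approximation in a strip is impossible.
\end{remark}

The spectral theory of small quasi-periodic potentials goes back to Dinaburg and Sinai \cite{DS} and Eliasson \cite{El}. Damanik and Goldstein \cite{DG1} proved two-sided estimates between their gaps and their Fourier coefficients. This led to global KdV solutions \cite{DG2}, homogeneity of the spectrum \cite{DGL1}, the description of the reflectionless isospectral torus \cite{DGL2}, and almost periodicity in time \cite{BDGL1}. The work closest to ours is that of Binder, Damanik, Goldstein and Luki\'c \cite{BDGL2}, who characterized the spectra of small potentials by their combs. All these results are perturbative. For the direct problem, Leguil, You, Zhao and Zhou \cite{LYZZ} obtained exponential decay of the gaps and homogeneity for subcritical discrete one-frequency operators by means of almost reducibility; see \cite{GYZ} for exact rates in the almost Mathieu case. The periodic model for Theorem~B is \cite{MO} together with Trubowitz's theorem \cite{Tr}, and a limit-periodic counterpart is due to Pastur and Tkachenko \cite{PT}. Theta functions of infinite genus were introduced for Hill's equation in \cite{MT2}. We also rely on the theory of Sodin and Yuditskii \cite{SY}.

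Our proofs use neither a KAM scheme nor Aubry duality. The difficulty in Theorem~A is that the points $k_m$ are dense, so that a charge on one slit can be screened by charges on its many small neighbors. \emph{Since the charges are integers, screening is expensive.} This gives a lower bound for $\cE(n)$ which is linear in $n$ and has the sharp constant.

For the converse, we first show that the vanishing of $L$ in a strip forces $\log\|T(x)\|=O(|x|^\ve)$ for every $\ve>0$. It follows that the Green function is holomorphic in the whole strip, with a mild bound as $E$ approaches the spectrum. \emph{On the other hand, the Dirichlet eigenvalue in $G_m$ oscillates $|m|$ times along a suitable closed curve on $\IT^\nu$.} The two facts are compatible only if $G_m$ is exponentially short.

Section~\ref{sec.2} treats the geometry of combs. Sections~\ref{sec.3} and~\ref{sec.4} contain the analysis of subcritical potentials, and Section~\ref{sec.5} that of the series \eqref{eq:tau}. The theorems are proved in Section~\ref{sec.6}.

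\section{Comb Domains and the Geometry of the Spectrum}\label{sec.2}

Set $E_0=\min\Sigma$, $G_0=(-\infty,E_0)$ and $k_0=0$. Statements about $G_m$ always refer to open gaps. We use the following standard facts; see \cite{JM,PF,Cr}. Apart from the labels, they hold for every real almost periodic potential.

\smallskip
(F1) $N$ is continuous, and $\pi N(E)\ge(E-\|V\|_\infty)_+^{1/2}$. Thus $|E_m^\pm|\le C|m|^2$. If $\|V-V'\|_\infty<\dist(E,\Sigma)$, then $V$ and $V'$ have the same value of $N(E)$.

(F2) $L$ is non-negative and subharmonic in $\IC$, and positive and harmonic off $\Sigma$. As a function of $(V,E)$, with the uniform norm for $V$, it is upper semicontinuous, and it is continuous where $E\notin\Sigma$. If $V$ has mean zero, then
\begin{equation}\label{eq:Lbounds}
|\imm\sqrt{E-E_0}|\le L(E)\le|\imm\sqrt E|+C,\qquad L(-t^2)=t+O(t^{-3})\quad(t\to\infty).
\end{equation}

(F3) There is a holomorphic map $\kappa$ from $\IC_+$ into the first quadrant with $\imm\kappa=L$, $\Ree\kappa'>0$ and $\kappa(\infty)=\infty$. Its real part extends continuously to $\IR$, where it equals $\pi N$.

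(F4) For $E\notin\Sigma$, let $\psi_\pm$ be the solutions decaying at $\pm\infty$, and let
$$
g(E,\theta)=\frac{\psi_+\psi_-}{\psi_+\psi_-'-\psi_+'\psi_-}\Big|_{x=0}
$$
be the diagonal Green function. It is a Herglotz function of $E$, so for real $\theta$
\begin{equation}\label{eq:herg}
|g(E,\theta)|^{\pm1}\le C(1+|E|^2)/|\imm E| .
\end{equation}
There is $\mu_m(\theta)\in\overline{G_m}$ such that $g<0$ on $(E_m^-,\mu_m)$ and $g>0$ on $(\mu_m,E_m^+)$. If $\mu_m\in G_m$, set $\sigma_m=\pm1$ according to which of $\psi_\pm(0)$ vanishes at this energy. The \emph{Dirichlet data} $(\mu_m,\sigma_m)$, with $\sigma_m$ ignored at the edges, range over a circle. They depend continuously on $\theta$ and $V$. For $E\in G_m$, the line spanned by $(\psi_+(0),\psi_+'(0))$ is also a map from $\IT^\nu$ to a circle. Along $\theta+x\omega$ both maps make one turn for each zero of $\psi_+$. These zeros have density $m\omega$, so both maps have degree $\pm m$.

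(F5) If $L=0$ on $\Sigma$, then the operator is reflectionless on $\Sigma$ for every $\theta$; see \cite{Ko,Re}. If in addition $\sum\gamma_m<\infty$, then
\begin{equation}\label{eq:product}
g(E,\theta)=\frac1{2\sqrt{E_0-E}}\prod_m\frac{\mu_m-E}{\sqrt{(E_m^--E)(E_m^+-E)}} .
\end{equation}
Here the factor with index $m$ means $\exp\big(\frac12\int_{G_m}\frac{\sgn(\mu_m-t)}{t-E}\,dt\big)$.

(F6) A closed set $S$ is \emph{homogeneous} if $|S\cap(E-\delta,E+\delta)|\ge c\delta$ for all $E\in S$ and $\delta>0$. Let $S$ be homogeneous and obtained from a half-line by removing gaps of finite total length. Then a reflectionless operator with spectrum $S$ is determined by its Dirichlet data and has purely absolutely continuous spectrum \cite{SY,GY}.

\begin{lemma}\label{lem:comb}
Let $V$ be a potential with $L=0$ on $\Sigma$ and $h_m\to0$ as $|m|\to\infty$. Then the function $\kappa$ of {\rm(F3)} maps $\IC_+$ conformally onto $\cD(h)$, and $\Sigma=\Sigma(h)$.
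\end{lemma}

\begin{proof}
By (F2), $L$ is continuous, so $\kappa$ is continuous up to $\IR$. It is injective since $\Ree\kappa'>0$. For real $E$, the point $\kappa(E)=\pi N(E)+iL(E)$ runs down the imaginary axis and then along the positive half-axis, with an excursion to the height $h_m$ over each $G_m$. Thus $\kappa(\IC_+)$ is a domain in the first quadrant with the same boundary as $\cD(h)$, and the two coincide. Finally, \eqref{eq:norm} follows from \eqref{eq:Lbounds}.
\end{proof}

\begin{lemma}\label{lem:geom}
Assume that $L=0$ on $\Sigma$ and $h_m=O(|m|^{-p})$ for every $p$. There are $A,C,c>0$ such that

$(1)$ $\dist(G_l,G_m)\ge c(|l|+|m|)^{-A}$ for distinct $l,m\in\cM\cup\{0\}$;

$(2)$ $C^{-1}|m|^{-1}\gamma_m\le h_m\le C|m|^{2A}\gamma_m$;

$(3)$ $\Sigma$ is homogeneous.
\end{lemma}

\begin{proof}
$(1)$ By an \emph{$s$-wall} we mean the imaginary axis or a slit with $h_m\ge s$. By \eqref{eq:dioph} and the decay of $h_m$, there is $s_0>0$ such that for $s\le s_0$ any two $s$-walls are at least $100s$ apart. Call $x+2is$, $x>0$, an \emph{$s$-point} if its horizontal distance to every $s$-wall is at least $4s$. The vertical ray above an $s$-point stays at distance at least $s$ from $\partial\cD(h)$.

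Let $k_l<k_m$ and $s=\min(s_0,(k_m-k_l)/100)$. There is an $s$-point $p$ with $k_l+4s\le\Ree p\le k_m-4s$. Compare $\cD(h)$ with the rectangle $|\Ree(k-p)|<4s$, $0<\imm k<4s$. This shows that the part of $\partial\cD(h)$ where $k_l<\Ree k<k_m$ has harmonic measure at least $c$ at $p$. Its preimage under $\kappa$ lies in $[E_l^+,E_m^-]$. Therefore
$$
\dist(G_l,G_m)\ge c\imm\kappa^{-1}(p).
$$

From an $s$-point with $s\le s_0$, move by $4s$ away from the nearest $s$-wall and then up by $2s$. This path stays at distance at least $s$ from the boundary and ends at a $2s$-point. After $O(1+\log(s_0/s))$ such steps the scale exceeds $s_0$. We then move up above all slits, and from there to a fixed point of $\cD(h)$. Altogether this is a Harnack chain of $O(\log(2+k_m)+\log(s_0/s))$ disks. Since $\imm\kappa^{-1}$ is positive and harmonic, $\imm\kappa^{-1}(p)\ge c(s/(2+k_m))^{C}$. Now use \eqref{eq:dioph}.

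$(2)$ The function $L$ is continuous, of order $O(|E|^{1/2})$, and harmonic off $\IR\setminus G_m$. The Poisson formula for this doubly slit plane reads (compare \cite{KK})
$$
L(E)=\frac1\pi\int_{\IR\setminus G_m}\frac{\sqrt{(E-E_m^-)(E_m^+-E)}}{|t-E|\sqrt{(t-E_m^-)(t-E_m^+)}}\,L(t)\,dt,\qquad E\in G_m .
$$
Take $E$ to be the midpoint and keep only $t<E_0$, where $L(t)\ge\sqrt{E_0-t}$. This gives $h_m\ge\gamma_m/(4\sqrt{E_m^+-E_0})$, and hence the first inequality. The same formula and part $(1)$ give
$$
h_m\le\gamma_m\Big(\int_{G_0}\frac{L(t)\,dt}{\dist(t,G_m)^2}+\sum_{l\ne m}\frac{h_l\gamma_l}{\dist(G_l,G_m)^2}\Big)\le C|m|^{2A}\gamma_m .
$$

$(3)$ We argue as in \cite{DGL1}. Let $E\in\Sigma$. By $(1)$, the interval $(E-\delta,E+\delta)$ meets at most one gap with $|m|\le c'\delta^{-1/A}$, and that gap covers at most half of it. By $(2)$, the other gaps have total length at most $\delta/2$ if $\delta\le\delta_0$. For $\delta>\delta_0$, the measure of $\Sigma$ in the interval is at least $\max(\delta_0/2,\,\delta-\sum\gamma_m)$.
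\end{proof}

\section{A Multi-Scale Estimate for Transfer Matrices with Vanishing Lyapunov Exponent in a Strip}\label{sec.3}

The tools of this section come from Bourgain and Goldstein \cite{BG} and Goldstein and Schlag \cite{GS}; see \cite{BJ} for their use near a vanishing exponent. We begin with a form of the avalanche principle of \cite{GS}, under a hypothesis of the type used in \cite{DK}.

\begin{lemma}\label{lem:AP}
Let $A_j\in SL(2,\IC)$ obey $\|A_j\|\ge M$ and $\|A_{j+1}A_j\|\ge\delta\|A_{j+1}\|\|A_j\|$ for all $j$, where $\delta M\ge10$.

$(1)$ One has
$$
\log\|A_n\cdots A_1\|=\log\|A_n\|+\sum_{j=1}^{n-1}\log\frac{\|A_{j+1}A_j\|}{\|A_{j+1}\|}+O(n).
$$

$(2)$ If $(A_j)_{j\in\IZ}$ is bounded, then it is uniformly hyperbolic, and the projections onto the stable lines along the unstable ones have norm at most $3/\delta$.
\end{lemma}

\begin{proof}
Write $A_j/\|A_j\|=q_jp_j^*+R_j$ with unit vectors $p_j,q_j$ and $\|R_j\|\le\delta^2/100$. The number $\rho_j=\|A_{j+1}A_j\|/(\|A_{j+1}\|\|A_j\|)\ge\delta$ differs from $|p_{j+1}^*q_j|$ by at most $3\delta^2/100$. Let $\cC_j=\{\xi:|p_j^*\xi|\ge\delta|\xi|/2\}$. If $\xi\in\cC_j$ and $p_j^*\xi=1$, then $A_j\xi/\|A_j\|$ is within $\delta/50$ of $q_j$. Hence for $\xi\in\cC_j\setminus\{0\}$,
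$$
\Big|\frac{|p_{j+1}^*A_j\xi|}{\rho_j\|A_j\|\,|p_j^*\xi|}-1\Big|\le\frac1{20},\qquad|p_{j+1}^*A_j\xi|\ge0.9\,\delta|A_j\xi| .
$$
In particular $A_j\cC_j\subset\cC_{j+1}$. Since $\cC_1$ contains $p_1$ and also an orthonormal basis, $(1)$ follows by iteration. The cones are strictly invariant, and $|p_j^*\xi|$ grows by a factor of at least $9$ at each step. This gives uniform hyperbolicity. Unit unstable vectors obey $|p_j^*\xi|\ge0.9\,\delta$, while stable vectors lie outside $\cC_j$. So the sine of the angle between them is at least $0.4\,\delta$.
\end{proof}

For real $E$ let $k=(1+|E|)^{1/2}$, and let $\tilde T$ be the transfer matrix acting on $(k\psi,\psi')$. Its generator is a skew-symmetric matrix plus a matrix whose only entry is $(V-E+k^2)/k$. Thus, if $|V|\le K$ in $\IT_r$ and $E\ge-K$, then
\begin{equation}\label{eq:apriori}
\log\|\tilde T(x;E,\theta)\|\le(2K+1)|x|,\qquad\theta\in\IT_r .
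\end{equation}

\begin{prop}\label{prop:growth}
Let $|V|\le K$ in $\IT_r$ and $E\ge-K$. Assume that $L(E,y)=0$ whenever $\max|y_j|<r$. Then for all $r'<r$ and $0<\ve<1$,
$$
\log\|\tilde T(x;E,\theta)\|\le C(1+|x|)^\ve,\qquad x\in\IR,\quad\theta\in\IT_{r'},
$$
where $C$ depends only on $\omega,r,r',\ve,K$.
\end{prop}

\begin{proof}
Set $u_x(\theta)=\log\|\tilde T(x;E,\theta)\|$. These functions are non-negative and plurisubharmonic, and $u_{-x}(\theta)=u_x(\theta-x\omega)$. Let $\beta=\min(\ve/4,1/(16b_0))$.

We claim the following. If $\ve\le a\le1$ and $u_x\le C(1+|x|)^a$ in a strip, then the same bound holds with the exponent $a-\beta/2$, and a new constant, in every narrower strip. Starting from \eqref{eq:apriori}, at most $2/\beta+1$ applications of the claim prove the proposition.

Fix a torus $\IT^\nu+iy$ at a definite distance from the boundary of the strip, and let $\ell(X)$ be the mean of $u_X$ over it. The Fourier coefficients of a subharmonic function bounded by $1$ in an annulus are $O(1/|j|)$; see \cite[Chapter~4]{Bo}. Applying this in each variable, we get $\sum_{|m|>P}|\hat u_X(m)|^2\le CX^{2a}/P$.

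Now average $u_X(\cdot+t\omega)$ over $0\le t\le X^{1/2}$. By the cocycle identity this changes $u_X$ by at most $CX^{a/2}$. By \eqref{eq:dioph} it multiplies $\hat u_X(m)$, $0<|m|\le P$, by $O(P^{b_0}X^{-1/2})$. With $P=X^{1/(4b_0)}$ we obtain $\|u_X-\ell(X)\|_{L^2}\le CX^{a-2\beta}$. Hence
\begin{equation}\label{eq:dev}
|u_X-\ell(X)|\le X^{a-\beta}\quad\text{and}\quad|u_{2X}-\ell(2X)|\le X^{a-\beta}
\end{equation}
outside a set of measure $CX^{-2\beta}$.

Let $\Delta(X)=\ell(2X)-\ell(X)$, and suppose that
\begin{equation}\label{eq:big}
\Delta(X)\ge X^{a-\beta/2}
\end{equation}
for some $X\ge X_0$, where $X_0$ is a large constant. Put $J=\lceil X^\beta\rceil$. Outside a set of $\theta$ of measure $CX^{-\beta}$, the bounds \eqref{eq:dev} hold at all points $\theta+jX\omega$, $0\le j<2J$. For these $\theta$, Lemma~\ref{lem:AP} applies to the matrices $\tilde T(X;E,\theta+jX\omega)$ with
$$
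\log M=\ell(X)-X^{a-\beta},\qquad\log\delta=\ell(2X)-2\ell(X)-3X^{a-\beta}.
$$
It yields $u_{nX}(\theta)=n\Delta(X)+O(JX^{a-\beta})$ for $n=J$ and $n=2J$. For the remaining $\theta$ we use $0\le u_{nX}\le CJX^a$. Integrating, we find
$$
\Delta(JX)=J\Delta(X)+O(JX^{a-\beta})\ge J\Delta(X)\,(1-CX^{-\beta/2}).
$$
So \eqref{eq:big} holds at the scale $JX$ as well. By iteration we get scales $X_i\to\infty$ along which $\Delta(X_i)/X_i$ is bounded below by a positive number. This is impossible, since $\ell(X)/X\to L(E,y)=0$.

Thus \eqref{eq:big} fails for all $X\ge X_0$. Summation over dyadic scales gives $\ell(X)\le C(1+X)^{a-\beta/2}$, uniformly in $y$. Since $u_X\ge0$, the claim follows from the sub-mean value inequality on polydisks.
\end{proof}

\begin{corollary}\label{cor:closed}
Let the potentials $V_j$ converge to $V$ uniformly on $\IT_r$. Assume that for each $j$ and a dense set of energies in the spectrum of $V_j$, the exponent of $V_j$ vanishes whenever $\max|y_i|<r$. Then $V$ is subcritical and $\rsub(V)\ge r$.
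\end{corollary}

\begin{proof}
Every $E\in\Sigma$ is a limit of such energies $E_j$. The bound of Proposition~\ref{prop:growth} for $(V_j,E_j)$ is uniform in $j$, so it holds for $(V,E)$.
\end{proof}

\section{Green Functions at Complex Phases and the Decay of the Gaps}\label{sec.4}

In this section $V$ is subcritical and $0<r<\rsub(V)$. Constants may depend on $V$, $\omega$, $r$ and $\ve$.

\begin{lemma}\label{lem:allE}
For every $\ve>0$ and all $E\in\IC$, $x\in\IR$, $\theta\in\IT_r$,
$$
\log\|T(x;E,\theta)\|\le|x|L(E)+C(1+|x|)^\ve+C\log(2+|E|).
$$
Moreover, $L(E,y)=L(E)$ if $\max|y_j|<r$.
\end{lemma}

\begin{proof}
Let $f$ be one of the two entries in the first row of $T$. Proposition~\ref{prop:growth} gives $\log|f|\le C(1+|x|)^\ve$ for $E\in\Sigma$. For fixed $x$ and $\theta$, the function $\log|f|-|x|L(E)$ is subharmonic in $\IC\setminus\Sigma$. It is bounded above by \eqref{eq:Lbounds}, because $|f|\le C_x\exp(|x||\imm\sqrt E|)$. By the extended maximum principle it is at most $C(1+|x|)^\ve$ everywhere. The second row of $T$ is estimated by integrating \eqref{eq:schr}. It follows that $L(E,\pm y)\le L(E)$, and convexity in $y$ gives equality.
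\end{proof}

For $E\notin\Sigma$ and real $\theta$, let $\Pi(E,\theta)$ be the projection onto the line of $(\psi_+(0),\psi_+'(0))$ along that of $(\psi_-(0),\psi_-'(0))$. Its upper right entry is $-g(E,\theta)$.

\begin{prop}\label{prop:UH}
For every $E\in\IC\setminus\Sigma$, the function $\Pi(E,\cdot)$ extends holomorphically to $\IT_r$. For every $\ve>0$ it obeys
$$
\log\|\Pi(E,\theta)\|\le CL(E)^{-\ve}+C\log(2+|E|),\qquad\theta\in\IT_r .
$$
\end{prop}

\begin{proof}
By \eqref{eq:dioph} there is $B\ge2$ such that every orbit segment of length $X\ge1$ is $CX^{-1/B}$-dense in $\IT^\nu$. We may assume that $\ve<1/B$. Fix $r<r_1<\rsub(V)$, write $L=L(E)$, and set
$$
X=C_1\big(1+L^{-2}+\log^B(2+|E|)\big),\qquad F_x(\theta)=e^{-xL}\,T(x;E,\theta).
$$
By Lemma~\ref{lem:allE}, $\|F_x\|\le e^\Phi$ in $\IT_{r_1}$ for $0\le x\le3X$, where $\Phi=CX^{\ve/2}+C\log(2+|E|)\ge1$. If $C_1$ is large, then $XL\ge11\Phi$, and $\Phi X^{-1/B}$ is as small as we wish.

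Fix $\theta\in\IT_r$ and $x\in\{X,2X\}$. Let $S$ be the maximum of $\|F_{x+X}\|$ on the torus $\theta+\IT^\nu$. By subadditivity and $L(E,\imm\theta)=L$, we have $S\ge1$. The logarithm of this maximum is a convex function of $\imm\theta$. Hence $\|F_{x+X}\|\le3S$ within distance $c/\Phi$ of the torus. By the Cauchy estimates, $\|F_{x+X}\|\ge1/2$ on some ball of radius $c/\Phi$ in the torus. This ball contains a point $\theta-t\omega$ with $0\le t\le X$. Since
$$
F_{x+X}(\theta-t\omega)=F_{X-t}(\theta+x\omega)\,F_x(\theta)\,F_t(\theta-t\omega),
$$
we conclude that $\|F_x(\theta)\|\ge e^{-3\Phi}$.

This holds for every $\theta\in\IT_r$. So Lemma~\ref{lem:AP} applies to the matrices $T(X;E,\theta+jX\omega)$, $j\in\IZ$, with $M=e^{XL-3\Phi}$ and $\delta=e^{-5\Phi}$. The invariant lines of a uniformly hyperbolic holomorphic family depend holomorphically on the parameter. Thus $\Pi$ extends, and $\|\Pi\|\le3e^{5\Phi}$. Finally, $\Phi\le CL^{-\ve}+C\log(2+|E|)$.
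\end{proof}

Given $m\in\cM$, choose $\iota\in\{\pm1\}^\nu$ with $m\iota=|m|$. For a continuous function $f$ on $\IT^\nu$, let $D_m(f)$ be the uniform distance from $t\mapsto f(t\iota)$, $t\in\IR/\IZ$, to the trigonometric polynomials of degree less than $|m|$. This is a seminorm. Truncation of the Fourier series shows that for holomorphic $f$,
\begin{equation}\label{eq:approx}
D_m(f)\le Ce^{-2\pi r|m|}\sup_{\IT_r}|f| .
\end{equation}

\begin{lemma}\label{lem:poly}
One has $h_m=O(|m|^{-p})$ for every $p$.
\end{lemma}

\begin{proof}
Take $E\in G_m$ with $L(E)=h_m$, and set $f=(1,i)\,\Pi\Pi^{\mathsf T}(1,i)^{\mathsf T}$. For real $\theta$ we have $f=\|\Pi\|^2e^{2i\vartheta}$, where $\vartheta$ is the angle of the range of $\Pi$. Hence $|f|\ge1$, and by (F4) the curve $f(t\iota)$ winds $\pm|m|$ times around the origin. No trigonometric polynomial of lower degree does so. Therefore $D_m(f)\ge1$. Now \eqref{eq:approx}, Proposition~\ref{prop:UH} and (F1) give $2\pi r|m|\le Ch_m^{-\ve}+C\log(2+|m|)$, and $\ve$ is arbitrary.
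\end{proof}

In particular, Lemma~\ref{lem:geom} and formula \eqref{eq:product} apply to $V$.

\begin{prop}\label{prop:decay}
One has $h_m=O(e^{-2\pi r'|m|})$ for every $r'<\rsub(V)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:geom} it suffices to prove this for $\gamma_m$. Fix $0<r'<r<\rsub(V)$. Let $G_m$ be open, with $|m|$ large and with midpoint $E_*$. With $A$ from Lemma~\ref{lem:geom}, set
$$
R=|m|^2,\qquad d=R^{-A-1},\qquad\delta=\sum_{|l|>R}\gamma_l\le1 .
$$
Then $\gamma_m\le d$, and the disk $|E-E_*|\le2d$ meets no gap $G_l$ with $l\neq m$ and $|l|\le R$. The function
$$
Q(E,\theta)=\frac1{2\sqrt{E-E_0}}\prod_{l\ne m,\ |l|\le R}\frac{\mu_l(\theta)-E}{\sqrt{(E_l^--E)(E_l^+-E)}}
$$
is holomorphic in $E$ and free of zeros inside this disk. It is positive at $E_*$. Put $P(E,\theta)=(\mu_m(\theta)-E)\,Q(E,\theta)$.

Let $E$ lie on the circle $|E-E_*|=d$, with $\eta=|\imm E|>0$. By \eqref{eq:product},
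\begin{equation}\label{eq:P}
P(E,\theta)=\chi(E)\,g(E,\theta)\,e^{-u(E,\theta)} .
\end{equation}
Here $\chi$ does not depend on $\theta$, and $d/2\le|\chi|\le3d/2$. The function $u$ collects the factors with $|l|>R$, so that
$$
|u|\le\frac12\int_{-\delta/2}^{\delta/2}\frac{dt}{\sqrt{t^2+\eta^2}}\le\log\Big(1+\frac\delta\eta\Big).
$$

We first bound $D_m(P(E_*,\cdot))$ from below. By \eqref{eq:herg} and \eqref{eq:P}, $|Q|\ge c\eta^2R^{-2}$ on the circle. Since $\log|Q|$ is harmonic, $Q(E_*,\theta)\ge cd^2R^{-2}$. By (F4), there are $2|m|$ points on the curve $t\iota$ at which $\mu_m$ equals $E_m^-$ and $E_m^+$ alternately. A real trigonometric polynomial of degree less than $|m|$ cannot alternate in sign at $2|m|$ points. Hence
\begin{equation}\label{eq:lower}
D_m(P(E_*,\cdot))\ge cd^2R^{-2}\gamma_m .
\end{equation}

Next we bound it from above. On the circle, $L(E)\ge c\eta/|m|$ by \eqref{eq:Lbounds}, and $|e^{-u}-1|\le\delta/\eta$. Combining \eqref{eq:P}, \eqref{eq:approx}, \eqref{eq:herg} and Proposition~\ref{prop:UH}, we get
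$$
D_m(P(E,\cdot))\le R^C\eta^{-2}\big(e^{a-2\pi r|m|}+\delta\big),\qquad a=C(|m|/\eta)^\ve .
$$
Since $(a-b)_+\le a^2/b$ for $b>0$,
$$
\log\big(e^{a-2\pi r|m|}+\delta\big)\le\log\big(e^{\sqrt{|m|}-2\pi r|m|}+\delta\big)+a^2|m|^{-1/2}.
$$
The mean of $a^2$ over the circle is at most $C(|m|/d)^{2\ve}$. This is less than $|m|^{1/2}$ if we take $\ve=(20A+30)^{-1}$. The function $\log D_m(P(E,\cdot))$ is subharmonic, because $E\mapsto P(E,\cdot)$ is holomorphic with values in $C(\IT^\nu)$. The sub-mean value inequality and \eqref{eq:lower} now give
\begin{equation}\label{eq:rec}
\gamma_m\le R^{C}\big(e^{\sqrt{|m|}-2\pi r|m|}+\delta\big).
\end{equation}

It remains to iterate. Let $\bar\gamma(t)=\sup_{|l|\ge t}\gamma_l$. Since $\gamma_l$ decays faster than any power,
$$
R^C\delta\le\bar\gamma(R)^{3/4}R^C\sum_{|l|>R}\gamma_l^{1/4}\le\tfrac12\bar\gamma(R)^{3/4}.
$$
Thus \eqref{eq:rec} implies $\bar\gamma(t)\le\max\big(e^{-2\pi r't},\bar\gamma(t^2)^{3/4}\big)$ for all large $t$. By induction,
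$$
\bar\gamma(t)\le\max\big(e^{-2\pi r't},\,\bar\gamma(t^{2^j})^{(3/4)^j}\big),\qquad j\ge1 .
$$
Since $\bar\gamma(t^{2^j})\le t^{-2^j}$, the second entry tends to zero as $j\to\infty$.
\end{proof}

\section{Theta Functions Associated with Combs}\label{sec.5}

Assume first that $h$ has finite support. Then the normalized map $\kappa$ exists and is a Schwarz--Christoffel integral, and $\Sigma(h)$ is a half-line with gaps $G_m$, $m\in\cM_h$. Let $w_m$ be the harmonic measure of $\Sigma(h)\cap(-\infty,E_m^-]$ in $\IC\setminus\Sigma(h)$. Let $v_m$ be the holomorphic function in $\IC_+$ which has real part $w_m/2$ and is real on $G_0$.

On the two-sheeted surface of $\Sigma(h)$, take the ovals over the gaps as $a$-cycles. Then $v=(v_m)$ is the vector of normalized Abelian integrals of the first kind, and the $b$-periods of $d\kappa$ are $2\pi U$, where $U=(m\omega)_{m\in\cM_h}$. By the bilinear relations, the period matrix is $iB$ with
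$$
n\cdot Bn=4\iint_{\IC_+}|n\cdot v'|^2 .
$$
Let $\Theta(\vp)=\sum_n\exp(-\pi n\cdot Bn)\,e(n\cdot\vp)$. We need the following classical results \cite{IM}; see \cite[Chapter~3]{BBEIM}, \cite[Chapter~1]{GH}, and, for the formulation with harmonic measures, \cite{SY}.

\smallskip
(G1) The reflectionless operators with spectrum $\Sigma(h)$ have the potentials
$$
q_\vp(x)=-2\partial_x^2\log\Theta(\vp+xU),\qquad\vp\in(\IR/\IZ)^{\cM_h}.
$$
For each of them, the function in (F3) is $\kappa$. (The usual additive constant in this formula is the mean value, which vanishes by \eqref{eq:norm}.) All Dirichlet data occur, and the quantities
\begin{equation}\label{eq:abel}
\vp_m+\frac12\sum_l\sigma_l\big(w_m(\mu_l)-w_m(E_l^-)\big)\pmod 1
\end{equation}
do not depend on $\vp$.

(G2) For $E\in\IC_+$, and for $E$ in the interior of $\Sigma(h)$, the functions
\begin{equation}\label{eq:BA}
e^{\pm i\kappa(E)x}\,\Theta(\vp+xU\pm v(E))/\Theta(\vp+xU)
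\end{equation}
solve the equation with potential $q_\vp$. Their Wronskian is non-zero and does not depend on $\vp$.

(G3) There is a real vector $\zeta$ such that $q_{\vp+t\zeta}(x)$ solves the KdV equation for every $\vp$.

\begin{lemma}\label{lem:period}
If $h$ has finite support, then $\pi n\cdot Bn=\cE(n)$. Consequently $V_z(x\omega)=q_\vp(x)$.
\end{lemma}

\begin{proof}
The function $u=\imm(n\cdot v)\circ\kappa^{-1}$ is bounded and harmonic in $\cD(h)$. It vanishes on the imaginary axis, is constant on each slit, and has zero normal derivative on the real axis. Extend it evenly to the right half-plane, and let $\lambda=-\Delta u$. This measure is carried by the slits. By the Cauchy--Riemann equations, $\lambda(\Gamma_m)$ is twice the increment of $\Ree(n\cdot v)$ over $G_m$, up to a sign which does not depend on $m$. Replacing $u$ by $-u$ if necessary, we get $\lambda(\Gamma_m)=n_m$.

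The Green potential of $\lambda$ is $2\pi u$. It is constant on each slit, so $\lambda$ minimizes $I$ among the measures with these charges. Finally, $I(\lambda)=2\pi\iint|\nabla u|^2=4\pi\iint_{\IC_+}|n\cdot v'|^2$.
\end{proof}

From now on $h\in\cZ$ is an arbitrary non-negative sequence.

\begin{prop}\label{prop:energy}
Let $0<r<r(h)$ and $t\ge0$. There is $C$ such that for all finitely supported integer sequences $n$,
$$
\cE(n)\ge\sum_m(2\pi r|m|+t)|n_m|-C .
$$
\end{prop}

\begin{proof}
Let $f$ be a Lipschitz function with compact support in the right half-plane, and put $\|f\|^2=\frac1{2\pi}\iint|\nabla f|^2$. Green's formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:dual}
I(\lambda)\ge2\int f\,d\lambda-\|f\|^2 .
\end{equation}
We will construct a suitable $f$ which is constant on every slit.

Choose $r<r_1<r_2<r(h)$ and $0<\ve\le1/6$ with $(1-3\ve)r_1\ge r$. Set
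$$
t_m=2\pi r_1|m|+2t,\qquad\bar h_m=C_0e^{-2\pi r_2|m|}\ge h_m,\qquad\rho_m=\delta|m|^{-4(\nu+1)b_0}.
$$
Let $\bar\Gamma_m\supset\Gamma_m$ be the slit of height $\bar h_m$. Write $l\prec m$ if $l\ne m$, $|l|\le|m|$ and $|k_l-k_m|\le2\rho_l$. By \eqref{eq:dioph}, this implies $|l|^{4(\nu+1)}\le C\delta^{1/b_0}|m|$. We fix $\delta$ so small that for all $m$,
\begin{equation}\label{eq:sparse}
\sum_{l\prec m}t_l\le2\pi r_1\ve\,|m|^{1/4},
\end{equation}
and also $\rho_m<|k_l-k_m|$ whenever $l\in\cM\cup\{0\}$, $l\ne m$, $|l|\le|m|$.

For all but finitely many $m$ we have $\bar h_me^{t_m}\le\rho_m$. For these $m$ let
$$
f_m(k)=\Big(t_m-\log\Big(1+\frac{\dist(k,\bar\Gamma_m)}{\bar h_m}\Big)\Big)_+ .
$$
The curve $\dist(k,\bar\Gamma_m)=s$ has length $2\pi s+4\bar h_m\le2\pi(s+\bar h_m)$. Hence $\|f_m\|^2\le t_m$. For the remaining $m$ let
$$
f_m(k)=t_m\big(1-|\Ree k-k_m|/\rho_m\big)_+\,b(\imm k),
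$$
where $0\le b\le1$ is a Lipschitz cutoff equal to $1$ on $[-C_0,C_0]$.

In both cases $0\le f_m\le t_m$, $f_m=t_m$ on $\Gamma_m$, and $f_m$ vanishes for $|\Ree k-k_m|\ge\rho_m$. Moreover, \emph{$f_m$ is constant on every slit $\Gamma_l$}. This is obvious in the second case. In the first case, $f_m$ vanishes on $\Gamma_l$ if $l\neq m$ and $|l|\le|m|$. If $|l|>|m|$, then $\Gamma_l$ is shorter than $\bar\Gamma_m$, so the distance to $\bar\Gamma_m$ is constant on it.

Let $f=\sum_m(\sgn n_m)f_m$. If $n_m\ne0$, then \eqref{eq:sparse} gives $(\sgn n_m)f\ge(1-\ve)t_m$ on $\Gamma_m$. Therefore every admissible $\lambda$ obeys
$$
\int f\,d\lambda\ge(1-\ve)\sum_m t_m|n_m| .
$$
For $l\neq m$, the supports of $f_l$ and $f_m$ meet only if $l\prec m$ or $m\prec l$. Also $\|f_m\|^2\le Ct_m$ for all $m$. Hence, by \eqref{eq:sparse},
\begin{align*}
\|f\|^2&\le\sum_{n_m\ne0}\Big(\|f_m\|^2+2\|f_m\|\sum_{l\prec m}\|f_l\|\Big)\\
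&\le\sum_{n_m\ne0}\big(\|f_m\|^2+C|m|^{3/4}\big)\le C+(1+\ve)\sum_{n_m\ne0}t_m .
\end{align*}
Since the $n_m$ are integers, the last sum is at most $\sum t_m|n_m|$. Now \eqref{eq:dual} yields $I(\lambda)\ge(1-3\ve)\sum t_m|n_m|-C$.
\end{proof}

Define $\Theta(\vp)=\sum_n\exp(-\cE(n))\,e(n\cdot\vp)$, so that $\tau_z(\theta)=\Theta((\vp_m+m\theta)_m)$. Let $h^j$ be obtained from $h$ by replacing the entries with $|m|>j$ by zero. All objects attached to $h^j$ will carry the superscript $j$.

\begin{lemma}\label{lem:theta}
$(1)$ Let $r<r(h)$ and $t\ge0$. On the set of complex sequences $\vp$ with $|\imm\vp_m|\le r|m|+t$, the series for $\Theta$ converges absolutely and uniformly, and $\Theta^j\to\Theta$ uniformly.

$(2)$ $\Theta$ is continuous and strictly positive on the compact group $(\IR/\IZ)^{\cM_h}$.
\end{lemma}

\begin{proof}
$(1)$ By definition, $\cE^j(n)$ decreases to $\cE(n)$. By Proposition~\ref{prop:energy}, the terms of all the series are dominated by $C\exp(-c\sum|m||n_m|)$. The sum of these numbers over $n$ is $C\prod_m\coth(c|m|/2)<\infty$.

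$(2)$ Continuity follows from $(1)$. For positivity we use a special case of an inequality of Regev and Stephens-Davidowitz \cite{RS}, whose proof is short. For a class $\alpha$ of integer vectors modulo $2$, let
$$
\vartheta_\alpha(\vp)=\sum_{n\in\alpha}\exp(-\cE^j(n)/2)\,e(n\cdot\vp).
$$
This is real for real $\vp$. The parallelogram law for the quadratic form $\cE^j$ gives $\Theta^j(\vp+\vp')\Theta^j(\vp-\vp')=\sum_\alpha\vartheta_\alpha(\vp)\vartheta_\alpha(\vp')$. Apply the Cauchy--Schwarz inequality to the vectors $(\vartheta_\alpha(\vp))$ and $(\vartheta_\alpha(0))$, and let $j\to\infty$. We get
$$
\Theta(\vp)^4\le\Theta(2\vp)\,\Theta(0)^3 .
$$
Given $\vp$, choose representatives $\vp_m\in[0,1)$. Then $\Theta(2^{-i}\vp)\to\Theta(0)>0$ as $i\to\infty$. By repeated doubling, $\Theta(\vp)>0$.
\end{proof}

Write $V_{h,\vp}$ for $V_z$ with $z_m=h_me(\vp_m)$. By Lemma~\ref{lem:theta}, there is $r_0>0$ such that $\vp\mapsto V_{h,\vp}$ is a continuous map into the bounded holomorphic functions on $\IT_{r_0}$, and
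\begin{equation}\label{eq:unif}
\sup_\vp\,\sup_{\IT_{r_0}}|V_{h^j,\vp}-V_{h,\vp}|\to0,\qquad j\to\infty .
\end{equation}

\section{Proof of the Main Theorems}\label{sec.6}

\begin{proof}[Proof of Theorem A]
The statements about $\tau_z$ are contained in Lemma~\ref{lem:theta}. In particular, $V_z$ is a potential. We claim that
\begin{equation}\label{eq:half}
\rsub(V_z)\ge\min(\ran(V_z),r(z)).
\end{equation}
Let $r$ be smaller than the right-hand side. By \eqref{eq:dioph}, the equation $-2\partial_\omega^2f=V_z$ has a solution which is holomorphic near $\overline{\IT_r}$. On $\IT^\nu$ it differs from $\log\tau_z$ by a constant. Hence $\tau_z$ has no zeros in $\overline{\IT_r}$. The same is true of $\tau_{z^j}$ for large $j$, and $V_{z^j}\to V_z$ uniformly on $\IT_r$.

By analytic continuation, \eqref{eq:BA} gives a basis of solutions for $V_{z^j}$ at every $\theta\in\IT_r$. These solutions are bounded if $E$ is in the interior of $\Sigma(h^j)$. So Corollary~\ref{cor:closed} applies and proves \eqref{eq:half}.

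In particular $L=0$ on the spectrum $\Sigma$ of $V_z$. By (F2), it follows that
\begin{equation}\label{eq:Lconv}
L^j(E_j)\to L(E)\quad\text{whenever }E_j\to E .
\end{equation}
If $E$ lies in the gap of $V_z$ with label $m$, then $E\in G_m^j$ for large $j$ by (F1). Hence $L(E)\le h_m$. Conversely, let $h_m>0$, and choose $E_j\in G_m^j$ with $L^j(E_j)=h_m$. These points are bounded by (F1), and any limit point $E$ obeys $L(E)=h_m$. So $E\notin\Sigma$, and by (F1) its gap has the label $m$. Thus the heights of $V_z$ are the numbers $h_m$. Lemma~\ref{lem:comb} gives $\Sigma=\Sigma(h)$.
\end{proof}

Note that by \eqref{eq:unif} and (F1), the edges of $G_m^j$ converge to those of $G_m$. We need two more lemmas. The first step of the next proof is a comparison with the Martin function, as in \cite{EL}.

\begin{lemma}\label{lem:onto}
Let $W$ be a real almost periodic function of mean zero with spectrum $\Sigma(h)$, where $h\in\cZ$. Then $W(x)=V_{h,\vp}(x\omega)$ for some $\vp$.
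\end{lemma}

\begin{proof}
Let $L$ be the exponent of $V_{h,0}$, and $L_W$ that of $W$. The function $L_W-L$ is harmonic off $\Sigma(h)$, and bounded by \eqref{eq:Lbounds}. Its lower limit at each point of $\Sigma(h)$ is non-negative. Hence $L_W-L\ge0$. A positive harmonic function in $\IC\setminus[E_0,\infty)$ is at least $c/t$ at the point $-t^2$ for large $t$. By \eqref{eq:Lbounds}, this forces $L_W=L$. So $W$ is reflectionless by (F5).

Choose $\vp^j$ so that the Dirichlet data of $V_{h^j,\vp^j}$ at $\theta=0$ converge in each gap to those of $W$. This is possible by (G1). Along a subsequence $\vp^j\to\vp$, and then $V_{h^j,\vp^j}\to V_{h,\vp}$ uniformly by \eqref{eq:unif}. Thus $V_{h,\vp}(x\omega)$ and $W$ are reflectionless and have the same spectrum and the same Dirichlet data. By Lemma~\ref{lem:geom} and (F6), they coincide.
\end{proof}

\begin{lemma}\label{lem:inj}
The map $z\mapsto V_z$ is injective on $\cZ$.
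\end{lemma}

\begin{proof}
By Theorem~A, $V_z$ determines $h$. Assume that $V_{h,\vp}=V_{h,\vp'}$, and fix $m\in\cM_h$ and $E_*\in G_m$. By (F3), $L^j$ increases with $|\imm E|$. So for large $j$ we have $L^j\ge c_m>0$ on the line $\Ree E=E_*$. The maximum principle gives
\begin{equation}\label{eq:harm}
1-w_m^j\le L^j/c_m\quad(\Ree E\le E_*),\qquad w_m^j\le L^j/c_m\quad(\Ree E\ge E_*).
\end{equation}

Apply \eqref{eq:abel} to $V_{h^j,\vp}$ and $V_{h^j,\vp'}$ at $\theta=0$, and subtract. This expresses $\vp_m-\vp_m'$ modulo $1$ as a sum over $l$. By \eqref{eq:harm}, the term with $l\ne m$ is at most $h_l/c_m$ in modulus. It therefore suffices to show that each term tends to $0$ modulo $1$ as $j\to\infty$.

The Dirichlet data of the two potentials in $G_l^j$ have a common limit $(\mu_l,\sigma_l)$. If $\mu_l\in G_l$, then the signs eventually agree, and the bounded harmonic functions $w_m^j$ are equicontinuous near $\mu_l$. If $\mu_l$ is an edge, then by \eqref{eq:harm} and \eqref{eq:Lconv} both values of $w_m^j$ tend to the same number, $0$ or $1$. In either case the term tends to $0$ modulo $1$.
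\end{proof}

\begin{proof}[Proof of Theorem B]
The implication $(1)\Rightarrow(2)$ is Proposition~\ref{prop:decay}, and $(2)\Rightarrow(3)$ is Lemma~\ref{lem:comb}. The implication $(3)\Rightarrow(4)$ follows from Lemma~\ref{lem:onto}, since the line $x\omega$ is dense in $\IT^\nu$. Next, $(4)\Rightarrow(5)$ is \eqref{eq:unif}.

By \eqref{eq:half}, a finite-gap potential obeys $\rsub=\ran$. Hence $(5)\Rightarrow(1)$ follows from Corollary~\ref{cor:closed}. Injectivity is Lemma~\ref{lem:inj}. Finally, Proposition~\ref{prop:decay} says that $r(z)\ge\rsub(V_z)$. Together with \eqref{eq:half} and $\rsub\le\ran$, this gives \eqref{eq:radius}.
\end{proof}

\begin{proof}[Proof of part $(1)$ of Theorem C]
The bounds for $\gamma_m$ and the homogeneity follow from Lemma~\ref{lem:geom}, and absolute continuity from (F5) and (F6). It remains to construct the solutions.

The functions $v_m^j$ have real parts in $[0,1/2]$ and are real on $G_0^j$. By the Schwarz lemma they are bounded on compact subsets of $\IC_+$, uniformly in $m$ and $j$. Pass to a subsequence along which $v_m^j\to v_m$ for every $m$. By Lemma~\ref{lem:theta}, formula \eqref{eq:BA} gives solutions for $V_{h,\vp}$ whenever $E\in\IC_+$. Let $g_\vp$ be the diagonal Green function of $V_{h,\vp}$ at $\theta=0$. By (G2), the Wronskian
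\begin{equation}\label{eq:wr}
\frac{\Theta(\vp+v(E))\,\Theta(\vp-v(E))}{\Theta(\vp)^2\,g_\vp(E)}
\end{equation}
does not depend on $\vp$.

Now let $E\in\Sigma$, $E>E_0$, be such that the distances $d_m=\dist(E,G_m)$ are positive and obey $\log^+(1/d_m)=o(|m|)$. This excludes a set of Hausdorff dimension zero. By \eqref{eq:harm}, one of the functions $2\Ree v_m$ and $1-2\Ree v_m$ vanishes on $\Sigma\cap(E-d_m,E+d_m)$. This function is harmonic off $\Sigma$ and takes values in $[0,1]$. Since $\Sigma$ is homogeneous, it is at most $C(|E'-E|/d_m)^c$ at any point $E'$. Consequently
$$
|v_m'(E+i\eta)|\le C\eta^{-1}\min\big(1,(\eta/d_m)^c\big).
$$
Hence the limit $v_m(E)=v_m(E+i0)$ exists and has real part $0$ or $1/2$. Moreover, $|v_m(E+i\eta)|\le C(E)+C\log^+(1/d_m)$ for $0\le\eta\le1$.

By Lemma~\ref{lem:theta} we may let $\eta\to0$ in \eqref{eq:BA}. We obtain the solution $\psi(x)=e^{i\pi N(E)x}u_E(\theta+x\omega)$, where
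$$
u_E(\theta)=\Theta\big((\vp_m+m\theta+v_m(E))_m\big)\big/\tau_z(\theta).
$$
This function is holomorphic in $\IT_{\rsub(V)}$, by \eqref{eq:radius} and because $\tau_z$ has no zeros there.

To see that $\psi$ and $\overline\psi$ form a basis, note that $\sum\gamma_m/d_m<\infty$. By \eqref{eq:product}, the ratio $g_\vp/g_{\vp'}$ has a finite non-zero limit at $E+i0$ for all real $\vp,\vp'$. Furthermore, $\Theta(\vp-v(E))$ is the complex conjugate of $\Theta(\vp+v(E))$. So \eqref{eq:wr} shows that $\Theta(\vp+v(E))$ vanishes either for all real $\vp$ or for none. Its mean over $\vp$ equals $1$. Hence $\psi$ has no zeros. Every real solution has zeros, since $N(E)>0$. Therefore $\psi$ and $\overline\psi$ are linearly independent.
\end{proof}

\begin{proof}[Proof of parts $(2)$ and $(3)$ of Theorem C]
Part $(2)$ follows from Theorem~A and Lemma~\ref{lem:onto}.

By (G3), the functions $u^j(t)=V_{h^j,\vp+t\zeta^j}$ solve the KdV equation on $\IT^\nu$, with $\partial_\omega$ in the role of $\partial_x$. By \eqref{eq:unif} they are uniformly bounded in $\IT_{r_0}$. So their time derivatives are uniformly bounded in a narrower strip. Along a subsequence they converge, locally uniformly in $t$, to a solution $u(t)$ with $u(0)=V$.

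Fix $t$. Every limit point $\vp'$ of the sequence $\vp+t\zeta^j$ obeys $V_{h,\vp'}=u(t)$. By Lemma~\ref{lem:inj} there is only one such point. Thus $e(t\zeta_m^j)$ converges for every $t\in\IR$ and $m\in\cM_h$. By the Riemann--Lebesgue lemma, the sequence $\zeta_m^j$ is bounded, and hence it converges to some $\zeta_m$. We conclude that $u(t)=V_{h,\vp+t\zeta}$. This is the image of a linear flow on a compact abelian group under a continuous map, so it is almost periodic.
\end{proof}

\end{document}
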